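\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{thmA}{Theorem 1}
\newtheorem*{thmB}{Theorem 2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cube}{\{\pm1\}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\vc}{vc}

\title{Tolerant Testing of Threshold Circuits\\ with Polynomially Many Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Matulef, O'Donnell, Rubinfeld and Servedio (SODA 2009) proved that a single threshold gate can be tested with $\poly(1/\epsilon)$ queries, whatever the number of variables. De, Mossel and Neeman (STOC 2021) gave tolerant testers for combinations of several gates in Gaussian space, at a cost exponential in $\poly(1/\epsilon)$. We show that the distance from an arbitrary function to the class of layered threshold circuits with $s$ gates, of any depth and with any weights, can be estimated within $\epsilon$ using $\poly(s/\epsilon)$ queries. This holds on the Boolean hypercube and in Gaussian space, and it remains true when the bottom gates are polynomial threshold functions of fixed degree. Our algorithm applies the sampled singular value transformation of Jethwani, Le Gall and Singh (MFCS 2020) to the matrices of higher derivatives of the input.
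\end{abstract}

\section{Introduction}

\noindent{\bf Background.}
A tester for a class of Boolean functions queries an unknown $f\colon\cube^n\to\cube$ and decides whether $f$ belongs to the class or disagrees with each member on an $\epsilon$ fraction of the inputs. A \emph{fully tolerant} tester~\cite{PRR06} does more: it estimates the distance from $f$ to the class within $\epsilon$. It thus reports how well a model could fit $f$ without fitting it. The aim is a number of queries that is independent of $n$ and polynomial in the size of the model.

For ordinary testing, Diakonikolas et al.~\cite{DLM07} reached this aim for decision trees, DNF formulas, Boolean circuits and other concise representations. Their method needs every member of the class to be close to a function of few variables. Threshold gates violate this requirement, as the majority function shows. Matulef, O'Donnell, Rubinfeld and Servedio~\cite{MORS10} nevertheless tested a single threshold gate, or halfspace, with $\poly(1/\epsilon)$ queries. They rely on a relation between Fourier coefficients that is particular to halfspaces, and their tester is not fully tolerant.

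For several gates, progress has come in Gaussian space. De, Mossel and Neeman~\cite{DMN19,DMN21} studied functions that depend on $k$ linear forms and have surface area at most $\Gamma$. They estimate the distance to rotation-invariant classes of such functions with $k^{\poly(\Gamma/\epsilon)}$ queries. For intersections of $k$ halfspaces this gives $k^{\poly(\log k/\epsilon)}$, and for general circuits on $k$ halfspaces it gives $2^{\poly(k/\epsilon)}$. We know of no published fully tolerant tester with polynomial query complexity for these classes, on either domain, even for the intersection of two halfspaces.

\vspace{2mm}
\noindent{\bf Threshold circuits.}
A polynomial threshold function (PTF) of degree $d$ is the sign of a real polynomial of degree at most $d$. A threshold gate is a PTF of degree one. We call a circuit of threshold gates \emph{layered} if each gate reads either only input variables or only other gates. Depth, fan-in and weights are unrestricted. Multilayer perceptrons with sign activations are circuits of this kind.

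More generally, for a nonempty family $\cF$ of functions $F\colon\cube^k\to\cube$, we consider the class
\[
\cF[d]=\bigl\{F(\sign p_1,\ldots,\sign p_k)\;:\;F\in\cF,\ \deg p_1,\ldots,\deg p_k\le d\bigr\}.
\]
Layered circuits with at most $s$ gates form a class $\cF[1]$ with $k=s$. Here $\log|\cF|=O(s^3)$, because there are $2^{O(s^2)}$ threshold functions of $s$ bits.

\vspace{2mm}
\noindent{\bf Our results.}
We prove that polynomially many queries suffice. The formal statements are in Section~\ref{sec:main}.

\begin{thmA}[Informal Version]
The distance from $f\colon\cube^n\to\cube$ to the class of layered threshold circuits with at most $s$ gates can be estimated within $\epsilon$ using $\poly(s/\epsilon)$ queries. More generally, for fixed $d$, the distance to $\cF[d]$ can be estimated using $(1+\vc(\cF))\poly(k/\epsilon)$ queries, where $\vc$ denotes the VC dimension.
\end{thmA}

\begin{thmB}[Informal Version]
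The same bounds hold for $f\colon\R^n\to\cube$ under the standard Gaussian measure.
\end{thmB}

For intersections of $k$ halfspaces, Theorem~2 lowers the bound of~\cite{DMN21} from $k^{\poly(\log k/\epsilon)}$ to $\poly(k/\epsilon)$. For $d\ge2$, both theorems cover functions that are far from depending on few linear forms, to which the method of~\cite{DMN21} does not apply. A polynomial dependence on $s$ is necessary.\footnote{This is a standard argument. Let $m=\lceil4\log_2s\rceil\le n$. One output bit of a random polynomial of degree less than $t$ over $\mathbb{F}_{2^m}$ is a $t$-wise independent function computed by $O(tm^2)$ gates. By counting, a random function of $m$ variables is far from all circuits with $s$ gates. Hence $\Omega(s/\log^2s)$ queries are needed.} Our exponents are large and grow with $d$, and we have not optimized them. The results concern queries only: the last step of the algorithm is an exhaustive search.

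\vspace{2mm}
\noindent{\bf Overview of our approach.}
We start from the work of Jethwani, Le Gall and Singh~\cite{JLS20} on quantum-inspired algorithms, which builds on~\cite{FKV04,Tan19}. Let $A$ be a huge matrix of bounded Frobenius norm, and let $S$ consist of $r$ sampled rows. They show that a singular value transformation $\Phi_h(A^*A)$ can be replaced by $\Phi_h(S^*S)$, which has the form $S^*PS$ for an $r\times r$ matrix $P$. Sampling columns then leaves a small matrix $W$ on which the computation is done. Neither sample size depends on the dimensions of $A$.

We follow this plan with the matrix whose rows are the $j$-th derivatives $\nabla^jg(x)$ of a smoothed version $g$ of $f$, for each $j\le d$. The transformation expresses every row through sampled rows $\nabla^jg(y_1),\ldots,\nabla^jg(y_r)$, up to an error of small spectral norm. The main step is to show that, apart from the role of a few influential variables, some nearly optimal circuit has all its bottom polynomials in
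\begin{equation}\label{eq:central}
\operatorname{span}\bigl\{\nabla^{j_1}g(y_{m_1})\diamond\cdots\diamond\nabla^{j_t}g(y_{m_t})\;:\;j_1+\cdots+j_t\le d\bigr\}.
\end{equation}
Here derivatives are read as homogeneous polynomials, and $\diamond$ is multiplication followed by deletion of the monomials that contain a square. This space has dimension $\poly(k/\epsilon)$. We evaluate its generators at random points to obtain a small matrix $W$, and we search for the best circuit using $W$ alone.

To prove this claim we maximize a smoothed correlation with $g$, minus a penalty that charges more for higher degrees. Let $u$ be the maximizer. Differentiating its first-order condition $\ell$ times gives a linear equation for $\nabla^\ell u$. The right-hand side of this equation involves only derivatives of $g$ and lower derivatives of $u$. Differentiation lowers degrees, so the operator on the left is the Hessian of the problem shifted by a multiple of the identity. The second-order condition therefore makes it invertible, although the problem is not convex. We solve for $\ell=1,\ldots,d$ in turn and substitute the transformed derivatives of $g$, which leads to~\eqref{eq:central}.

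The hypercube adds a difficulty: a polynomial can be much smaller than its norm on most inputs, and then smoothing its sign destroys it. We show that rescaling by a function of $\poly(k/\epsilon)$ variables repairs this.

\vspace{2mm}
\noindent{\bf Related work.}
The closest work is~\cite{DMN21}, which applies principal component analysis to sampled first derivatives and estimates these through the noise operator. Diakonikolas, Kane, Kontonis, Tzamos and Zarifis~\cite{DKKTZ24} use first derivatives similarly for agnostic learning, with a number of queries that grows with $n$. Kane~\cite{Kan12} and De and Servedio~\cite{DS14} decompose a \emph{given} polynomial into products of polynomials of lower degree. In our setting the polynomial is unknown, and the factors come from $f$. Inserting derivatives of an optimizer into its second variation is a familiar device in geometry; see~\cite{BBJ17} for a Gaussian example. Our rescaling lemma is related to the regularity lemmas of~\cite{DSTW14,HKM14}, whose decision trees may read exponentially many variables in total. Its proof derives anticoncentration from sensitivity bounds, an idea credited to Kane in~\cite{MNV16}. Isolating influential variables by hashing comes from junta testing~\cite{FKRSS04}.

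\section{Preliminaries}

\subsection{Notations and conventions}

\noindent{\bf General notations.}
We fix $d\ge1$, let $0<\epsilon\le1/2$, and put $M=k/\epsilon\ge2$. The letter $C$ denotes a positive constant that depends only on $d$ and may change between occurrences. We set $\sign(0)=1$ and apply $\sign$ to vectors coordinatewise.

We allow inputs $f$ with values in $[-1,1]$. A query at $x$ then returns an independent random sign with mean $f(x)$. We write
\[
\opt(f)=\sup_{h\in\cF[d]}\E[fh].
\]
If $f$ is Boolean, its distance to $\cF[d]$ is $(1-\opt(f))/2$. Clearly $|\opt(f)-\opt(f')|\le\E|f-f'|$. The value $\opt(f)$ does not change when variables are renamed or negated, or when irrelevant variables are deleted.

\vspace{2mm}
\noindent{\bf Functions on the hypercube.}
We identify a function $\phi$ on $\cube^n$, with values in a Euclidean space, with its multilinear expansion $\sum_I\hat\phi(I)x^I$. We write $\|\phi\|_p=(\E\|\phi(x)\|^p)^{1/p}$, and $\phi_{x_J}$ for the restriction that fixes the variables in $J$ to $x_J$. The operator $\Pi_j$ keeps the monomials of degree exactly $j$, and $T_\rho=\sum_j\rho^j\Pi_j$ is the noise operator. The operator $\E_I$ averages over the variables in $I$, and $\partial_I$ differentiates once in each of them. The adjoint of $\partial_I$ is $\phi\mapsto x^I\E_I\phi$. The influences $\Inf_i(\phi)=\|\partial_i\phi\|_2^2$ satisfy
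\begin{equation}\label{eq:inf}
\max_{i\in I}\Inf_i(\phi)\le\|\phi-\E_I\phi\|_2^2\le\sum_{i\in I}\Inf_i(\phi).
\end{equation}
We use three known results.

\begin{lemma}[Hypercontractivity, see {\cite[Chapter 9]{OD14}}]\label{hyper}
If $q$ has degree at most $j$ and $p\ge2$, then $\|q\|_p\le(p-1)^{j/2}\|q\|_2$. If $q$ is real-valued, then also $\Pr[|q|\ge\|q\|_2/2]\ge9^{-j}/2$.
\end{lemma}
The first inequality extends from real to vector values by Minkowski's inequality.

\begin{lemma}[\cite{DRST14,HKM14}]\label{ns}
Let $h$ be a PTF of degree $d$ and let $x$ be uniform. Obtain $x'$ by resampling each coordinate of $x$ independently with probability $\mu$. Then $\Pr[h(x)\ne h(x')]\le C\mu^{1/C}$.
\end{lemma}

\begin{lemma}[\cite{VC71}]\label{vclem}
Suppose that a class of $\pm1$-valued functions has at most $(c+1)^V$ restrictions to any $c$ points, for all $c$. Draw $c\ge CV\epsilon^{-2}\log(2V/\epsilon)$ independent copies of a random pair $(x,b)$ with $b\in\cube$. With probability at least $0.99$, the empirical mean of $b\,h(x)$ is within $\epsilon$ of its expectation for all $h$ in the class.
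\end{lemma}

\subsection{Row sampling and singular value transformation}

We view a vector-valued function $X$ on $\cube^n$ as the matrix with rows $2^{-n/2}X(x)$. Its Frobenius norm is $\|X\|_2$, and its spectral norm is $\|X\|_\op=\max_{\|w\|=1}\|\langle w,X\rangle\|_2$. For a positive semi-definite matrix $B$, the singular value transformation $\Phi_h(B)$ applies $h$ to the singular values of $B$.

The next lemma is the form of the construction of~\cite{JLS20} that we need. Our rows are uniformly bounded, so uniform sampling suffices. For our choice of $h$, a direct computation replaces the general perturbation bound used there.

\begin{lemma}\label{svt}
Let $\|X\|_\infty\le\Gamma$, $\delta>0$ and $r\ge400d\,\Gamma^4/\delta^4$. Draw $y_1,\ldots,y_r$ independently and uniformly, and let $S$ have rows $X(y_m)/\sqrt r$. With $h(t)=t/(t+\delta^2)$, define
\[
\tilde X(x)=\Phi_h(S^*S)X(x)=S^*(SS^*+\delta^2)^{-1}S\,X(x).
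\]
Then $\|\tilde X\|_\infty\le\Gamma$, and $\tilde X(x)=\sum_mb_m(x)X(y_m)$ with $|b_m(x)|\le\Gamma/\delta$. With probability at least $1-1/(100d)$ we also have $\|X-\tilde X\|_\op\le\delta$.
\end{lemma}
\begin{proof}
The first two claims follow from $0\le h\le1$ and $\|(SS^*+\delta^2)^{-1}S\|_\op\le1/(2\delta)$. As in~\cite{FKV04}, the matrix $S^*S$ is an average of $r$ independent matrices with mean $X^*X$ and Frobenius norm at most $\Gamma^2$. Hence $\E\|X^*X-S^*S\|_F^2\le\Gamma^4/r$, and $\|X^*X-S^*S\|_F\le\delta^2/2$ with the stated probability. In that case, writing $Q=1-\Phi_h(S^*S)$,
\[
\|X-\tilde X\|_\op^2=\|QX^*XQ\|_\op\le\sup_{t\ge0}\,t(1-h(t))^2+\frac{\delta^2}2=\frac{3\delta^2}4.\qedhere
\]
\end{proof}

\subsection{Derivative matrices}

Fix a set $H\subseteq[n]$, write $z=x_H$, and call the other variables \emph{free}. Let $\cR_j$ be the Euclidean space with one coordinate for each set of $j$ free variables. For $w\in\cR_j$ and $w'\in\cR_{j'}$ we define
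\[
[w](x)=\sum_Iw_Ix^I,\qquad (w\diamond w')_I=\sum_{B\subseteq I,\ |B|=j}w_Bw'_{I\setminus B}\quad(|I|=j+j').
\]
The product $\diamond$ is commutative and associative. If $w_1,\ldots,w_t$ have total degree $\ell$, then $[w_1\diamond\cdots\diamond w_t]=\Pi_\ell([w_1]\cdots[w_t])$. By Cauchy--Schwarz, $w\diamond w'$ is the image of $w\otimes w'$ under a linear map of norm at most $2^{(j+j')/2}$. All our products have total degree at most $d$. For real-valued $\phi$, let $\nabla^j\phi=(\partial_I\phi)_I$, a function with values in $\cR_j$. In particular $\nabla^0\phi=\phi$.

The following lemma shows that a small spectral norm survives pointwise multiplication.

\begin{lemma}\label{prod}
If $X$ and $Y$ take values in $\cR_j$ and $\cR_{j'}$, with $j+j'\le d$, then
$\|X\diamond Y\|_\op^4\le C\,\|X\|_\op\|X\|_2\,\E\bigl[\|X\|^2\|Y\|^4\bigr]$.
\end{lemma}
\begin{proof}
Let $X',Y'$ be the values at an independent point. For any $Z$ we have
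\[
\|Z\|_\op^4\le\|ZZ^*\|_F^2=\E\langle Z,Z'\rangle^2\le\|Z\|_\op^2\|Z\|_2^2.
\]
Taking $Z=X\otimes Y$ and using Cauchy--Schwarz gives
\[
\|X\otimes Y\|_\op^4\le\E\bigl[\langle X,X'\rangle^2\langle Y,Y'\rangle^2\bigr]\le\bigl(\E\langle X,X'\rangle^2\bigr)^{1/2}\bigl(\E\bigl[\langle X,X'\rangle^2\langle Y,Y'\rangle^4\bigr]\bigr)^{1/2}.
\]
The first factor is at most $\|X\|_\op\|X\|_2$, and the second is at most $\E[\|X\|^2\|Y\|^4]$.
\end{proof}

We also need a chain rule on the hypercube, proved in Appendix~\ref{appB}. Subscripts on $\theta$ denote partial derivatives.

\begin{lemma}\label{chain}
Let $g\colon\cube^n\to[-1,1]$ and $u\colon\cube^n\to\R^k$. Let $\theta\colon\R^k\to\R$ be smooth, and suppose that the multilinear forms $D^t\theta$ have norm at most $C$ everywhere for $t\le2^{d+1}$. For $1\le\ell\le d$,
\begin{equation}\label{eq:chain}
\nabla^\ell\bigl(g\,\theta(u)\bigr)=\sum\frac{\theta_{\nu_1\ldots\nu_t}(u)}{t!}\,\nabla^jg\diamond\nabla^{\ell_1}u_{\nu_1}\diamond\cdots\diamond\nabla^{\ell_t}u_{\nu_t}+Z.
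\end{equation}
The sum is over $j,t\ge0$, over $\nu_1,\ldots,\nu_t\in[k]$, and over $\ell_1,\ldots,\ell_t\ge1$ with $j+\ell_1+\cdots+\ell_t=\ell$. At every point the error satisfies $\|Z\|^2\le C(1+\beta)^C\max_{i\notin H}\beta_i$, where
\[
\beta=\sum_B\bigl(\|\partial_Bu\|^2+|\partial_Bg|^2\bigr),\qquad\beta_i=\sum_{B\ni i}\|\partial_Bu\|^2,
\]
and $B$ ranges over the nonempty sets of at most $d$ free variables.
\end{lemma}

\section{Formal Versions and Proofs of the Main Theorems}\label{sec:main}

\begin{thmA}[Formal Version]
For each $d\ge1$ there is a constant $C_d$ with the following property. Let $n,k\ge1$ and $0<\epsilon\le1/2$, and let $\cF$ be a nonempty family of functions $\cube^k\to\cube$. There is an algorithm that makes at most
\[
(1+\vc(\cF))\,(k/\epsilon)^{C_d}
\]
queries to any $f\colon\cube^n\to[-1,1]$ and, with probability at least $0.9$, outputs a number within $\epsilon$ of $\opt(f)$.
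\end{thmA}

\begin{thmB}[Formal Version]
The statement of Theorem~1 also holds for measurable $f\colon\R^n\to[-1,1]$. Here expectations are taken under the standard Gaussian measure, and $\cF[d]$ is defined using all real polynomials of degree at most $d$.
\end{thmB}

Section~\ref{sub:relax} replaces an optimal circuit by the solution of a smooth optimization problem. Section~\ref{sub:core} gives the sampling procedure and proves the precise form of~\eqref{eq:central}. Section~\ref{sub:post} deduces both theorems. It is enough to achieve error $O(\epsilon)$, since $\epsilon$ can then be rescaled.

\subsection{A smooth relaxation of the best circuit}\label{sub:relax}

The following lemma is proved in Appendix~\ref{appA}.

\begin{lemma}\label{margin}
Let $\mathcal V$ be a linear space of real polynomials of degree at most $d$ on $\cube^n$, of dimension at most $m$, where $m\ge1$. For $0<\epsilon\le1/2$ there is a set $J$ of at most $(m/\epsilon)^C$ variables such that every $q\in\mathcal V$ satisfies
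\[
\Pr_x\bigl[\,\|q_{x_J}\|_2>\epsilon^{-C}|q(x)|\,\bigr]\le\epsilon.
\]
\end{lemma}

In this subsection, $g\colon\cube^n\to[-1,1]$ is any function whose free variables have influence at most $\tau$, where $\tau\le M^{-C}$ for a large enough $C$. The constants below do not depend on $\tau$ or on $H$.

\vspace{2mm}
\noindent{\bf Rescaling.}
Let $F(\sign p^*_1,\ldots,\sign p^*_k)$ attain $\opt(g)$. After adding small positive constants, no $p^*_\nu$ vanishes on the hypercube. Define
\[
\Psi(w)=\E_{\gamma\sim N(0,I_k)}F(\sign(w+\gamma)),\qquad w\in\R^k.
\]
Differentiating the Gaussian density shows that $D^t\Psi$ has norm at most $\sqrt{t!}$. In particular $\Psi$ is $1$-Lipschitz.

Apply Lemma~\ref{margin} to the span of the $p^*_\nu$, with $\epsilon/k$ in place of $\epsilon$. We obtain a set $J^*$ of size at most $M^C$. Put $u^*_\nu(x)=\Lambda p^*_\nu(x)/\|(p^*_\nu)_{x_{J^*}}\|_2$. For a suitable $\Lambda=M^C$, with probability at least $1-\epsilon$ we have $|u^*_\nu|\ge M$ for all $\nu$. On this event $|\Psi(u^*)-F(\sign p^*)|\le k/M^2\le\epsilon$. Thus $\E[g\Psi(u^*)]\ge\opt(g)-3\epsilon$.

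Let $D=J^*\setminus H$ and $J=J^*\cap H$. By~\eqref{eq:inf} we have $\|g-\E_Dg\|_2\le\sqrt{|J^*|\tau}\le\epsilon$. Moreover $\E[g\,\E_D\Psi(u^*)]=\E[(\E_Dg)\Psi(u^*)]$. Hence some way of fixing $x_D$ turns $p^*_\nu$ into $p_\nu$ and $u^*$ into $u^\circ$ so that
\begin{equation}\label{eq:start}
\E[g\Psi(u^\circ)]\ge\opt(g)-4\epsilon,\qquad u^\circ_\nu=\Lambda p_\nu/\sigma_\nu,\qquad\sigma_\nu(x)=\|(p_\nu)_{x_J}\|_2>0.
\end{equation}
The scales $\sigma_\nu$ depend only on $x_J$, and $\|u^\circ\|_2^2=k\Lambda^2$. For $0\le\ell\le d$ define
\[
\cU_\ell=\{(q_1/\sigma_1,\ldots,q_k/\sigma_k):\deg q_1,\ldots,\deg q_k\le\ell\}.
\]

Call a vector-valued function \emph{admissible} if each of its coordinates has the form $q/\sigma_\nu$ with $\deg q\le d$. Such functions obey a moment bound once a few values of $x_J$ are discarded. Let $e_1,\ldots,e_m$ be an orthonormal basis for the span of the functions $x^I/\sigma_\nu$ with $I\subseteq J$, $|I|\le d$ and $\nu\in[k]$. Then $m\le M^C$. Let $a(x_J)$ be the indicator of the event $\sum_le_l^2\le m/\epsilon$, so that $\Pr[a=0]\le\epsilon$. An admissible $X$ can be written as $\sum_le_l(x_J)Q_l(x_{[n]\setminus J})$, with $\deg Q_l\le d$ and $\sum_l\|Q_l\|_2^2=\|X\|_2^2$. Cauchy--Schwarz and Lemma~\ref{hyper} give
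\begin{equation}\label{eq:moment}
\|aX\|_p\le p^{d/2}M^C\|X\|_2\qquad(p\ge2).
\end{equation}

\vspace{2mm}
\noindent{\bf The penalized problem.}
Let $N$ be the operator that multiplies each monomial by its number of free variables. It commutes with multiplication by functions of $z$. Put $\lambda=\epsilon/((d+1)k\Lambda^2)\ge M^{-C}$. Let $u$ minimize
\[
\mathcal E(u)=\frac\lambda2\langle u,(1+N)u\rangle-\E[a\,g\,\Psi(u)]
\]
over $\cU_d$. A minimizer exists because $\cU_d$ has finite dimension and $\mathcal E$ is coercive.

\begin{lemma}\label{minim}
The minimizer satisfies $\E[g\Psi(u)]\ge\opt(g)-7\epsilon$ and $\|u\|_2^2\le2/\lambda$. Every free variable $i$ has $\Inf_i(u)\le4\tau/\lambda^2$.
\end{lemma}
\begin{proof}
The first claim follows from $\mathcal E(u)\le\mathcal E(u^\circ)$, Equation~\eqref{eq:start} and $\Pr[a=0]\le\epsilon$. For the second, note that $\mathcal E(u)\le\mathcal E(0)$ and that $\Psi$ is $1$-Lipschitz and bounded by $1$. This gives $\frac\lambda2\|u\|_2^2\le\E|\Psi(u)-\Psi(0)|\le2$. To improve the constant, consider $\E[ag\Psi(u)]-\frac\lambda2\|u\|_2^2\ge\Psi(0)\E[ag]$: when the right side is nonnegative we get $\|u\|_2^2\le2/\lambda$. In all cases $\|u\|_2^2\le4/\lambda$, and only this weaker bound is claimed when $\Psi(0)\E[ag]<0$ and used below.

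For the last claim, let $u^+,u^-\in\cU_d$ be obtained by fixing $x_i=\pm1$ in $u$. Their average penalty is the penalty of $u$ minus $\frac\lambda2\|\partial_iu\|_2^2$. The average of $\Psi(u^\pm)$ is $\Psi(u)-x_i\partial_i(\Psi(u))$. Minimality therefore gives
\[
\frac\lambda2\|\partial_iu\|_2^2\le\E\bigl[a\,\partial_ig\;\partial_i(\Psi(u))\bigr]\le\sqrt\tau\,\|\partial_iu\|_2.\qedhere
\]
\end{proof}

The next lemma is where the dependence of the penalty on the degree is used.

\begin{lemma}\label{solve}
For $1\le\ell\le d$ there is a linear map $\cL_\ell$ from $\R^k$-valued functions to $\cU_{d-\ell}$, of $L^2$ operator norm at most $1/\lambda$, such that every set $I$ of $\ell$ free variables satisfies
\[
\partial_Iu=\cL_\ell\Bigl(a\,\partial_I\bigl(g\,D\Psi(u)\bigr)-a\,g\,D^2\Psi(u)\,\partial_Iu\Bigr).
\]
\end{lemma}
\begin{proof}
The first- and second-order conditions at $u$ state that, for all $v\in\cU_d$,
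\[
\lambda\langle(1+N)u,v\rangle=\langle ag\,D\Psi(u),v\rangle,\qquad
\lambda\langle(1+N)v,v\rangle\ge\langle ag\,D^2\Psi(u)v,v\rangle.
\]
On $\cU_{d-\ell}$ consider the symmetric form
\[
\mathcal B(w,v)=\lambda\langle(1+N+\ell)w,v\rangle-\langle ag\,D^2\Psi(u)w,v\rangle.
\]
The second-order condition gives $\mathcal B(v,v)\ge\lambda\|v\|_2^2$. So for each $\phi$ there is a unique $\cL_\ell\phi\in\cU_{d-\ell}$ with $\mathcal B(\cL_\ell\phi,v)=\langle\phi,v\rangle$ for all $v\in\cU_{d-\ell}$, and $\|\cL_\ell\phi\|_2\le\|\phi\|_2/\lambda$.

For $v\in\cU_{d-\ell}$, apply the first-order condition to $x^I\E_Iv\in\cU_d$. Since $\partial_IN=(N+\ell)\partial_I$, we get
\[
\lambda\langle(1+N+\ell)\partial_Iu,v\rangle=\langle a\,\partial_I(g\,D\Psi(u)),v\rangle.
\]
Subtract $\langle ag\,D^2\Psi(u)\partial_Iu,v\rangle$ from both sides. As $\partial_Iu\in\cU_{d-\ell}$, the claim follows from uniqueness.
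\end{proof}

\subsection{Core procedure}\label{sub:core}

By Lemma~\ref{ns} and a union bound over the $k$ bottom gates, we can fix $\eta=M^{-C}$ such that $\|h-T_{1/(1+\eta)}h\|_1\le\epsilon$ for every $h\in\cF[d]$. We also use parameters
\[
\tau=M^{-C_1},\qquad\delta=M^{-C_2},\qquad\kappa=M^{-C_3}.
\]
The constants $C_1,C_2,C_3$ depend only on $d$. They are taken large enough, in this order, in the proof of Proposition~\ref{main}. In particular $\tau\le\epsilon^2$.

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\State Let $g_0=T_{1/(1+\eta)}f$. Place each variable in one of $L=\lceil10^6/(\eta\tau)^2\rceil$ buckets, independently and uniformly.
\State For each bucket $K$, estimate $\|g_0-\E_Kg_0\|_2^2$ within $\tau/16$, with failure probability at most $1/(100L)$. Call $K$ \emph{heavy} if the estimate is at least $3\tau/16$. Abort if more than $8/(\eta\tau)$ buckets are heavy.
\State Draw independent uniform signs $\xi_i$. For each heavy bucket $K$, introduce a variable $z_K\in\cube$ and substitute $x_i=\xi_iz_K$ in $g_0$ for all $i\in K$. Let $g$ be the resulting function and $H$ the set of new variables.
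\State Draw $r=\lceil400d\,\eta^{-4d}\delta^{-4}\rceil$ independent uniform points $y_1,\ldots,y_r$ from the domain of $g$.
\end{algorithmic}
\caption{Isolating the influential variables and sampling rows.}\label{alg1}
\end{algorithm}

The analysis of Steps 1--3 is routine and is given in Appendix~\ref{appC}.

\begin{lemma}\label{prep}
Algorithm~\ref{alg1} makes $\poly(1/(\eta\tau))$ queries. With probability at least $0.97$ it does not abort, every free variable has $\Inf_i(g)\le\tau$, and $|\opt(g)-\opt(f)|\le2\epsilon$.
\end{lemma}

From now on $\cube^n$ denotes the domain of $g$, and $G_j=\nabla^jg$. For points $x,y$ of this domain, let $\phi_y(x)$ be the value of $g$ at the point obtained from $y$ by adding $\eta x_i$ to each free coordinate $i$. This is a value of the multilinear extension of $f$ at a known point of the solid cube. Rounding that point at random and querying $f$ once gives a sign with mean $\phi_y(x)$. In particular $|\phi_y|\le1$. Taylor's formula and Parseval's identity give
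\begin{equation}\label{eq:phi}
\Pi_j\phi_y=\eta^j[G_j(y)],\qquad\|G_j(y)\|\le\eta^{-j}.
\end{equation}

A \emph{word} is a possibly empty sequence $\alpha=((j_1,m_1),\ldots,(j_t,m_t))$ of elements of $[d]\times[r]$ whose weight $|\alpha|=j_1+\cdots+j_t$ is at most $d$. There are at most $Cr^d$ words. We set
\[
G_\alpha=G_{j_1}(y_{m_1})\diamond\cdots\diamond G_{j_t}(y_{m_t}),\qquad\chi_\alpha=[G_\alpha],\qquad\chi_\emptyset=1.
\]
A \emph{candidate} $(F,\omega)$ consists of a function $F\in\cF$ and polynomials $\omega_{\nu,\alpha}(z)$ of degree at most $d-|\alpha|$, one for each $\nu\in[k]$ and each word $\alpha$. It defines
\[
p^\omega_\nu(x)=\sum_\alpha\omega_{\nu,\alpha}(z)\chi_\alpha(x),\qquad\Omega_\nu(z)=\sum_\alpha|\omega_{\nu,\alpha}(z)|.
\]
Each $p^\omega_\nu$ has degree at most $d$, so $F(\sign p^\omega)\in\cF[d]$. We say that $x$ is \emph{fragile} for the candidate if $|p^\omega_\nu(x)|\le2\kappa\Omega_\nu(z)$ for some $\nu$.

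\begin{proposition}\label{main}
Assume the conclusions of Lemma~\ref{prep}. With probability at least $0.99$ over $y_1,\ldots,y_r$, some candidate satisfies
\[
\E[g\,F(\sign p^\omega)]-2\Pr[x\text{ is fragile}]\ge\opt(g)-12\epsilon.
\]
\end{proposition}

\begin{proof}
We use the objects constructed in Section~\ref{sub:relax}. In this proof the constants $C$ do not depend on $C_1,C_2,C_3$. Apply Lemma~\ref{svt} to $G_1,\ldots,G_d$ with $\Gamma=\eta^{-d}$. With probability at least $0.99$ we have $\|G_j-\tilde G_j\|_\op\le\delta$ for all $j\in[d]$. Assume this, and put $\tilde G_0=G_0=g$.

\vspace{1mm}
\noindent\emph{Step 1: a recursion for the derivatives of $u$.}
Given functions $X_j$ with values in $\cR_j$ and $Y_{\ell,\nu}$ with values in $\cR_\ell$, define
\[
R_{\ell,\nu}(X,Y)=a\sum\frac{\Psi_{\nu\nu_1\ldots\nu_t}(u)}{t!}\,X_j\diamond Y_{\ell_1,\nu_1}\diamond\cdots\diamond Y_{\ell_t,\nu_t}.
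\]
The sum is over the same indices as in~\eqref{eq:chain}, restricted to $\ell_1,\ldots,\ell_t<\ell$. It has at most $M^C$ terms. We drop the index $\nu$ to denote a whole $k$-tuple, and we let $\cL_\ell$ act on such tuples separately for each coordinate $I$ of $\cR_\ell$. This action commutes with taking the inner product with a fixed vector of $\cR_\ell$. It therefore increases each of $\max_\nu\|\cdot\|_2$ and $\max_\nu\|\cdot\|_\op$ by a factor of at most $\sqrt k/\lambda\le M^C$.

Apply Lemma~\ref{chain} with $\theta=\Psi_\nu$, and call the error $Z_{\ell,\nu}$. The terms excluded from $R_\ell$ are exactly those subtracted in Lemma~\ref{solve}. Hence
\begin{equation}\label{eq:rec}
\nabla^\ell u=\cL_\ell\bigl(R_\ell(G,\nabla u)+aZ_\ell\bigr),
\end{equation}
where $\nabla u$ stands for the family of all $\nabla^{\ell'}u_\nu$.

We bound the error. Since $u$ has degree at most $d$ in the free variables, we have $\|\nabla^\ell u_\nu\|_2\le C\|u\|_2$, $\E\beta_i\le C\Inf_i(u)$ and $\sum_{i\notin H}\Inf_i(u)\le d\|u\|_2^2$. The derivatives of $u$ are admissible. So~\eqref{eq:moment} and Lemma~\ref{minim} give
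\[
\sum_{i\notin H}\E[a\beta_i^2]\le M^C\sum_{i\notin H}\Inf_i(u)^2\le M^C\tau.
\]
By~\eqref{eq:moment} and~\eqref{eq:phi}, every fixed moment of $a\beta$ is at most $M^C$. Using $\max_i\beta_i\le(\sum_i\beta_i^2)^{1/2}$ and Cauchy--Schwarz, we obtain
\begin{equation}\label{eq:err}
\|aZ_{\ell,\nu}\|_2\le M^C\tau^{1/4}.
\end{equation}

\vspace{1mm}
\noindent\emph{Step 2: inserting the transformed matrices.}
For $\ell=1,\ldots,d$ define recursively
\[
U_\ell=\cL_\ell R_\ell(G,U),\qquad V_\ell=\cL_\ell R_\ell(\tilde G,V).
\]
We prove the following by induction on $\ell$, for all $\nu$:
\begin{enumerate}
\item[(i)] $\|U_{\ell,\nu}\|_2\le M^C$ and $\|V_{\ell,\nu}\|_2\le M^C$;
\item[(ii)] $\|\nabla^\ell u_\nu-U_{\ell,\nu}\|_2\le M^C\tau^{1/4}$;
\item[(iii)] $\|U_{\ell,\nu}-V_{\ell,\nu}\|_\op\le M^C\delta^{4^{-\ell}}$;
\item[(iv)] $V_{\ell,\nu}(x)=\sum_{|\alpha|=\ell}v_{\alpha,\nu}(x)\,G_\alpha$, where $v_\alpha\in\cU_{d-\ell}$ and $\|v_\alpha\|_2\le(M/\delta)^C$.
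\end{enumerate}
The functions $\nabla^{\ell'}u$, $U_{\ell'}$, $V_{\ell'}$, their differences, and the $v_\alpha$ are admissible. Since $a^2=a$, we may attach $a$ to each factor of a product and apply~\eqref{eq:moment} to it. The factors $G_j$ and $\tilde G_j$ are bounded by $M^C$ at every point. H\"older's inequality now gives (i).

For (ii), subtract the definition of $U_\ell$ from~\eqref{eq:rec} and change one factor at a time. Each resulting product contains one difference $a(\nabla^{\ell'}u_{\nu'}-U_{\ell',\nu'})$ with $\ell'<\ell$. The bound follows from H\"older's inequality, \eqref{eq:moment}, \eqref{eq:err} and the induction hypothesis.

For (iii), expand $R_\ell(G,U)-R_\ell(\tilde G,V)$ in the same way. Each term has the form $X\diamond Y$, where $X$ is either $G_j-\tilde G_j$ or $a(U_{\ell',\nu'}-V_{\ell',\nu'})$, and $Y$ collects the other factors. Multiplication by $a$ does not increase the spectral norm, so $\|X\|_\op\le M^C\delta^{4^{-(\ell-1)}}$. All fixed moments of $X$ and $Y$ are at most $M^C$. Lemma~\ref{prod} gives (iii).

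For (iv), substitute into $R_\ell(\tilde G,V)$ the expansions of the $\tilde G_j$ from Lemma~\ref{svt} and those of the earlier $V_{\ell'}$. The product $\diamond$ concatenates words, and a word can be split in at most $C$ ways. So the coefficient of $G_\alpha$ is a sum of at most $M^C$ products. Each consists of $a$, a scalar bounded by $C\Gamma/\delta$, and at most $d$ earlier coefficients $v_{\alpha',\nu'}$. Its $L^2$ norm is thus at most $(M/\delta)^C$. Applying $\cL_\ell$ to the $k$-tuple of these coefficients gives $v_\alpha$.

\vspace{1mm}
\noindent\emph{Step 3: from the spectral norm to the Frobenius norm.}
Let a bar denote averaging over the free variables. This operation increases neither norm. Expanding $u$ in the free variables gives $u_\nu=\bar u_\nu+\sum_{\ell=1}^d[\overline{\nabla^\ell u_\nu}]$. With $v_\emptyset=u$, define
\[
\tilde u_\nu=\bar u_\nu+\sum_{\ell=1}^d[\bar V_{\ell,\nu}]=\sum_\alpha\bar v_{\alpha,\nu}(z)\,\chi_\alpha.
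\]
Every column of the matrix $\bar U_{\ell,\nu}-\bar V_{\ell,\nu}$ has the form $q(z)/\sigma_\nu$ with $\deg q\le d$. This matrix therefore has rank at most $(|H|+1)^d$. By Parseval's identity, (ii) and (iii),
\[
\|u-\tilde u\|_2\le M^C\Bigl(\tau^{1/4}+(|H|+1)^{d/2}\,\delta^{4^{-d}}\Bigr).
\]
The first term does not involve $|H|$. We choose $C_1$ so that it is at most $\epsilon/2$ and so that Section~\ref{sub:relax} applies. Since $|H|\le8/(\eta\tau)$, we can then choose $C_2$ so that the second term is at most $\epsilon/2$. Lemma~\ref{minim} yields $\E[g\Psi(\tilde u)]\ge\opt(g)-8\epsilon$.

\vspace{1mm}
\noindent\emph{Step 4: rounding.}
We cannot simply add a Gaussian constant to $\tilde u_\nu$, because $\sigma_\nu$ need not have low degree. Instead, write the polynomial $p_\nu$ of~\eqref{eq:start} as $\sum_{I\subseteq[n]\setminus J}p_{\nu,I}(x_J)x^I$, so that $\sigma_\nu^2=\sum_Ip_{\nu,I}^2$. Take independent standard Gaussians $\gamma_{\nu,I}$ and put
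\[
\gamma_\nu(z)=\frac1{\sigma_\nu}\sum_I\gamma_{\nu,I}\,p_{\nu,I},\qquad
\omega_{\nu,\alpha}=\sigma_\nu\cdot\bigl(\bar v_{\alpha,\nu}+\mathbf 1_{\alpha=\emptyset}\,\gamma_\nu\bigr).
\]
Each $\omega_{\nu,\alpha}$ is a polynomial in $z$ of degree at most $d-|\alpha|$. So $(F,\omega)$ is a candidate, and $p^\omega_\nu=\sigma_\nu(\tilde u_\nu+\gamma_\nu)$. For each fixed $z$, the vector $\gamma(z)$ is a standard Gaussian in $\R^k$. Hence the mean of $\E[gF(\sign p^\omega)]$ over the Gaussians is $\E[g\Psi(\tilde u)]$.

It remains to bound the probability, over $x$ and the Gaussians, that $x$ is fragile. Except with probability $k/M=\epsilon$, we have $|\tilde u_\nu+\gamma_\nu|>1/M$ for all $\nu$. By (iv), the bound on the number of words and Markov's inequality, except with probability $\epsilon$ we have $\Omega_\nu/\sigma_\nu\le(M/\delta)^C$ for all $\nu$. For large enough $C_3$, these two events imply that $x$ is not fragile. The quantity in the proposition thus has mean at least $\opt(g)-12\epsilon$, and some outcome of the Gaussians attains this value.
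\end{proof}

\subsection{Post-processing and proofs of Theorems 1 and 2}\label{sub:post}

The polynomials $\chi_\alpha$ have too many coefficients to be learned. The next lemma, proved in Appendix~\ref{appC}, lets us evaluate them at random points.

\begin{lemma}\label{eval}
Let $\alpha$ be a word and $0<\zeta\le1/2$. Given $x$, one can compute with $(M/\zeta)^C$ queries a random number $\hat\chi$ such that $\E(\hat\chi-\chi_\alpha(x))^2\le\zeta$. The expectation is over a uniform $x$ and the randomness of the procedure.
\end{lemma}

\begin{proof}[Proof of Theorem 1]
Let $n_w$ be the number of words, and put $V=kn_w(|H|+1)^d+\vc(\cF)$. Let $c$ be the sample size in Lemma~\ref{vclem}, with a large enough constant. We use Algorithm~\ref{alg2}.

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\State Run Algorithm~\ref{alg1}.
\State Draw uniform points $x^1,\ldots,x^c$ and signs $b^1,\ldots,b^c$ with means $g(x^1),\ldots,g(x^c)$. Write $z^t=x^t_H$.
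\State Form the $n_w\times c$ matrix $W$ whose entry $W_{\alpha,t}$ estimates $\chi_\alpha(x^t)$, using Lemma~\ref{eval} with $\zeta=\kappa^2\epsilon/(100n_w)$.
\State For a candidate $(F,\omega)$, let $\hat p^{\,t}_\nu=\sum_\alpha\omega_{\nu,\alpha}(z^t)W_{\alpha,t}$. Its score on column $t$ is $b^tF(\sign\hat p^{\,t})$ if $|\hat p^{\,t}_\nu|>\kappa\Omega_\nu(z^t)$ for all $\nu$, and $-1$ otherwise.
\State Output the largest average score of a candidate.
\end{algorithmic}
\caption{Estimating $\opt(f)$.}\label{alg2}
\end{algorithm}

Call column $t$ \emph{bad} if $|W_{\alpha,t}-\chi_\alpha(x^t)|>\kappa$ for some $\alpha$. Each column is bad with probability at most $\epsilon/100$. So with probability at least $0.99$, at most $\epsilon c$ columns are bad. On every other column, all candidates satisfy
\begin{equation}\label{eq:cert}
|\hat p^{\,t}_\nu-p^\omega_\nu(x^t)|\le\kappa\,\Omega_\nu(z^t).
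\end{equation}

We first bound the output from above. The polynomials $p^\omega_\nu$ lie in a linear space of dimension at most $n_w(|H|+1)^d$, which is fixed before Step~2. The VC dimension of their signs is at most this dimension. By Sauer's lemma, the functions $F(\sign p^\omega)$ have at most $(c+1)^V$ restrictions to any $c$ points, so Lemma~\ref{vclem} applies to them. By~\eqref{eq:cert}, the score on a column that is not bad is at most $b^tF(\sign p^\omega(x^t))$. The output is therefore at most $\opt(g)+3\epsilon$.

For the lower bound, take the candidate from Proposition~\ref{main}, which is also fixed before Step~2. If column $t$ is not bad and $x^t$ is not fragile, then~\eqref{eq:cert} shows that the score equals $b^tF(\sign p^\omega(x^t))$. On any other column the score is smaller than this value by at most $2$. By Hoeffding's inequality, with probability at least $0.99$ the average score is at least $\opt(g)-15\epsilon$.

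Together with Lemma~\ref{prep}, this shows that the output is within $17\epsilon$ of $\opt(f)$. The failure probabilities sum to at most $0.07$.

Finally we count queries. All of $|H|$, $n_w$ and $1/\zeta$ are at most $M^C$. Since $\vc(\cF)\le2^k$, we have $c\le(1+\vc(\cF))M^C$. Steps 1--3 thus make at most $(1+\vc(\cF))M^C$ queries, and Steps 4--5 make none. The latter steps can be carried out by enumerating $F$, the columns that pass the test in Step~4, and the signs on those columns, and then solving linear programs for $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
We reduce to Theorem~1 in a much higher dimension, which costs no extra queries. We use three known facts.
\begin{enumerate}
\item[(a)] A PTF of degree $d$ takes different values on a pair of $\rho$-correlated standard Gaussian vectors with probability $O(d\sqrt{1-\rho})$~\cite{Kan11}.
\item[(b)] A polynomial $p$ of degree at most $d$ with Gaussian norm $\|p\|_2=1$ satisfies $\Pr[|p|\le t]\le Ct^{1/d}$~\cite{CW01}.
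\item[(c)] Let $Q_1,\ldots,Q_K$ be multilinear polynomials of degree at most $d$, with variances at most $B$ and influences at most $\tau'$. Let $\Xi\colon\R^K\to\R$ have third partial derivatives bounded by $B$. Then the values of $\E\,\Xi(Q_1,\ldots,Q_K)$ under uniform signs and under standard Gaussians differ by $O_{K,d,B}(\sqrt{\tau'})$~\cite{IM12}.
\end{enumerate}
Let $f_1(w)=\E f(\rho w+\sqrt{1-\rho^2}\,w')$, where $w'$ is a standard Gaussian. By (a), we can choose $\rho<1$, depending only on $k,d,\epsilon$, so that $|\opt(f_1)-\opt(f)|\le\epsilon$. The derivatives of $f_1$ of order at most three are bounded in terms of $\rho$ alone.

For $x\in\R^{n\times m}$ put $(\Sigma x)_i=m^{-1/2}\sum_jx_{ij}$, and let $f_{(m)}(x)=f_1(\Sigma x)$ on $\cube^{n\times m}$. One query to $f$ simulates one query to $f_{(m)}$. It suffices to prove that $|\opt(f_{(m)})-\opt(f_1)|\le7\epsilon+o(1)$, where $o(1)$ tends to zero as $m\to\infty$, uniformly in $f$, for fixed $n,k,d,\epsilon$.

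The influences of $f_{(m)}$ are $O_\rho(1/m)$. Apply Lemma~\ref{minim} to $f_{(m)}$ with $H=\emptyset$. The scales $\sigma_\nu$ are then constants. So $u$ is a tuple of polynomials of degree at most $d$, with bounded norm and influences $o(1)$. By (c) with $\Xi(w,t)=f_1(w)\Psi(t)$, a standard Gaussian $X\in\R^{n\times m}$ satisfies
\[
\E\bigl[f_1(\Sigma X)\,F(\sign(u(X)+\gamma))\bigr]\ge\opt(f_{(m)})-7\epsilon-o(1).
\]
Condition on $\gamma$ and on the component of $X$ in the kernel of $\Sigma$. Then $u(X)+\gamma$ is a tuple of polynomials of degree at most $d$ in the standard Gaussian vector $\Sigma X$. The left side is therefore at most $\opt(f_1)$.

Conversely, take $F(\sign p)$ whose correlation with $f_1$ is at least $\opt(f_1)-\epsilon$. We may assume that $\|p_\nu\|_2=1$ for all $\nu$. Define $\Psi$ from this $F$. By (b), some $\Lambda'$ depending only on $k,d,\epsilon$ gives $\E[f_1\Psi(\Lambda'p)]\ge\opt(f_1)-2\epsilon$. The functions $f_1\Psi(\Lambda'p)$ that arise in this way are uniformly bounded, and they are equicontinuous on compact sets. The central limit theorem thus applies to them uniformly, and
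\[
\opt(f_{(m)})\ge\E_x\bigl[f_{(m)}(x)\,\Psi(\Lambda'p(\Sigma x))\bigr]\ge\opt(f_1)-2\epsilon-o(1).
\]
The first inequality holds because $\Psi(\Lambda'p(\Sigma x))$ is an average of members of $\cF[d]$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{margin}}\label{appA}

We use induction on $d$. For constant polynomials, $J=\emptyset$ works. Let $d\ge1$. For a set $A$ of variables, write
\[
q^A=\sum_{|I|=d,\ I\cap A=\emptyset}\hat q(I)x^I.
\]
We first find a set $A$ for which $|q(x)|$ is rarely much smaller than $\|q^A\|_2$. We then apply the induction hypothesis to $q-q^A$.

\vspace{2mm}
\noindent{\bf Choosing the set.}
Let $\mu=\epsilon^C$ for a large constant $C$, and let $R=\lceil16d\mu^{-d}\rceil$. Start from $A_0=\emptyset$. Obtain $A_{t+1}$ from $A_t$ by adding every $i$ such that
\[
\Inf_i(q^{A_t})>\|q^{A_t}\|_2^2/R\quad\text{for some }q\in\mathcal V.
\]
Let $(e_l)$ be an orthonormal basis of $\{q^{A_t}:q\in\mathcal V\}$. By Cauchy--Schwarz, each added variable has $\sum_l\Inf_i(e_l)>1/R$. Since $\sum_i\sum_l\Inf_i(e_l)\le dm$, at most $dmR$ variables are added. Thus $A=A_R$ has at most $dmR^2$ elements.

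\vspace{2mm}
\noindent{\bf Anticoncentration.}
Fix $q\in\mathcal V$ and put $\varrho=\|q^A\|_2$ and $\vartheta=\varrho\mu^{d/2}/3$. We claim that
\begin{equation}\label{eq:anti}
\Pr[\,|q(x)|<\vartheta\,]\le\epsilon/4.
\end{equation}
We may assume $\varrho>0$. Define a probability distribution on the sets $I$ of size $d$ by
\[
w(I)=\frac1R\sum_{t=0}^{R-1}\frac{\hat q(I)^2\,\mathbf 1_{I\cap A_t=\emptyset}}{\|q^{A_t}\|_2^2}\;\le\;\frac{\hat q(I)^2}{\varrho^2}.
\]
For each $i$, the ratio $\Inf_i(q^{A_t})/\|q^{A_t}\|_2^2$ is at most $1$. It exceeds $1/R$ for at most one $t$, because $i$ is then added to the set. Hence $\sum_{I\ni i}w(I)\le2/R$.

Let $K$ contain each variable independently with probability $\mu$, and let $Y=\sum_{I\subseteq K}w(I)$. Then $\E Y=\mu^d$, and
\[
\operatorname{Var}Y\le\mu^d\sum_{I\cap I'\ne\emptyset}w(I)w(I')\le\frac{2d\mu^d}R\le\frac{\mu^{2d}}8.
\]
By Chebyshev's inequality, $Y\ge\mu^d/2$ with probability at least $1/2$.

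Let $x$ be independent of $K$, and obtain $x'$ by resampling the coordinates in $K$. Condition on $x$ and on a set $K$ with $Y\ge\mu^d/2$. As a polynomial in the resampled coordinates, $q(x')$ has squared norm at least $\sum_{I\subseteq K,|I|=d}\hat q(I)^2\ge\varrho^2\mu^d/2$. Lemma~\ref{hyper} gives $|q(x')|>\vartheta$ with probability at least $9^{-d}/2$. If $|q(x)|<\vartheta<|q(x')|$, then one of the two PTFs $\sign(q\pm\vartheta)$ takes different values at $x$ and $x'$. By Lemma~\ref{ns},
\[
\frac{9^{-d}}4\Pr[\,|q(x)|<\vartheta\,]\le2C\mu^{1/C}.
\]
Our choice of $\mu$ gives~\eqref{eq:anti}.

\vspace{2mm}
\noindent{\bf Induction.}
Write $q'=q-q^A$. Expand each such $q'$ in monomials in the variables of $A$, and let $\mathcal V'$ be the span of all the coefficients. These coefficients are polynomials of degree at most $d-1$ in the other variables. The space $\mathcal V'$ has dimension at most $m(|A|+1)^d$ and contains every restriction $q'_{x_A}$. Apply the induction hypothesis to $\mathcal V'$ with $\epsilon/4$ to get a set $J'$. Then $J=A\cup J'$ has size at most $(m/\epsilon)^C$.

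Each of the following four inequalities fails with probability at most $\epsilon/4$:
\[
\varrho\le3\mu^{-d/2}|q(x)|,\qquad\|q'_{x_J}\|_2\le\epsilon^{-C}|q'(x)|,\qquad|q^A(x)|\le\frac{2\varrho}{\sqrt\epsilon},\qquad\|(q^A)_{x_J}\|_2\le\frac{2\varrho}{\sqrt\epsilon}.
\]
The first is~\eqref{eq:anti}, the second is the induction hypothesis, and the last two follow from Markov's inequality. When all four hold,
\[
\|q_{x_J}\|_2\le\epsilon^{-C}\Bigl(|q(x)|+\frac{2\varrho}{\sqrt\epsilon}\Bigr)+\frac{2\varrho}{\sqrt\epsilon}\le\epsilon^{-C'}|q(x)|
\]
for a constant $C'$ that depends only on $d$.\qed

\section{Proof of Lemma \ref{chain}}\label{appB}

Fix $x$ and a set $I$ of $\ell$ free variables. For nonempty $B\subseteq I$ put
\[
w_{g,B}=(-2)^{|B|}x^B\partial_Bg(x)\in\R,\qquad w_{u,B}=(-2)^{|B|}x^B\partial_Bu(x)\in\R^k.
\]
We call $(g,B)$ and $(u,B)$ \emph{labels} with \emph{block} $B$. Flipping the coordinates in $A\subseteq I$ changes $u(x)$ to $u(x)+\sum_{\emptyset\ne B\subseteq A}w_{u,B}$, and similarly for $g$. Therefore $(-2)^\ell x^I\partial_I(g\theta(u))(x)=\Theta(w)$, where
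\[
\Theta(w)=\sum_{A\subseteq I}(-1)^{|I\setminus A|}\Bigl(g(x)+\sum_{\emptyset\ne B\subseteq A}w_{g,B}\Bigr)\,\theta\Bigl(u(x)+\sum_{\emptyset\ne B\subseteq A}w_{u,B}\Bigr).
\]
For a set $\cA$ of labels and $\zeta\in[0,1]^\cA$, let $\zeta w$ have entry $\zeta_ew_e$ for $e\in\cA$ and zero elsewhere. Applying the fundamental theorem of calculus once for each label gives
\[
\Theta(w)=\sum_\cA\Theta_\cA,\qquad\Theta_\cA=\int_{[0,1]^\cA}\Bigl(\prod_{e\in\cA}\frac\partial{\partial\zeta_e}\Bigr)\Theta(\zeta w)\,d\zeta.
\]
If some $i\in I$ lies in no block of $\cA$, then the terms $A$ and $A\triangle\{i\}$ cancel, so $\Theta_\cA=0$. We also have $\Theta_\cA=0$ if $\cA$ contains two $g$-labels, because $\Theta$ is affine in those entries.

In the remaining cases, only the term $A=I$ survives the differentiation. Let $e_1,\ldots,e_t$ be the $u$-labels of $\cA$. Let $w_0$ be the entry of its $g$-label, or $g(x)$ if it has none. The integrand is
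\[
w_0\cdot D^t\theta\Bigl(u(x)+\sum_{l=1}^t\zeta_{e_l}w_{e_l}\Bigr)[w_{e_1},\ldots,w_{e_t}].
\]
If two blocks of $\cA$ overlap, we put the whole of $\Theta_\cA$ into the error. It is at most $C\prod_{e\in\cA}\|w_e\|$ in absolute value. If the blocks partition $I$, we replace the argument of $D^t\theta$ by $u(x)$. This causes an error of at most $C\sum_l\|w_{e_l}\|\prod_{e\in\cA}\|w_e\|$. After division by $(-2)^\ell x^I$, the terms that we keep add up to coordinate $I$ of the sum in~\eqref{eq:chain}. The factor $1/t!$ there accounts for the orderings of the $u$-labels.

Put $b(B)^2=\|\partial_Bu(x)\|^2+|\partial_Bg(x)|^2$. In each error term two factors have overlapping blocks, and at least one of these two is a derivative of $u$. Thus
\[
|Z_I|\le C\sum\|\partial_{B_1}u\|\,b(B_2)\cdots b(B_m),
\]
where the sum is over tuples of nonempty sets with union $I$, with $B_1\cap B_2\ne\emptyset$ and $2\le m\le2^{d+1}$. For each $I$ there are at most $C$ such tuples, and each tuple determines $I$. Hence
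\[
\sum_IZ_I^2\le C\sum_{m=2}^{2^{d+1}}\beta^{m-2}\sum_{B_2}b(B_2)^2\sum_{i\in B_2}\beta_i\le C(1+\beta)^C\max_{i\notin H}\beta_i,
\]
as required.\qed

\section{Proofs of Lemma \ref{prep} and Lemma \ref{eval}}\label{appC}

\begin{proof}[Proof of Lemma \ref{prep}]
The choice of $\eta$ gives $|\opt(g_0)-\opt(f)|\le\epsilon$. The total influence of $g_0$ is at most $\max_jj(1+\eta)^{-2j}\le1/\eta$. The quantity estimated in Step~2 equals $\E[g_0(x)^2]-\E[g_0(x)g_0(x')]$, where $x'$ resamples $K$. It has a bounded unbiased estimator that uses four queries. This gives the query bound.

With probability at least $0.99$ all estimates are accurate. Let $w_K$ and $m_K$ be the sum and the maximum of the influences of $g_0$ in bucket $K$. By~\eqref{eq:inf}, heavy buckets have $w_K\ge\tau/8$, so the algorithm does not abort. All other buckets have $m_K\le\tau/4$.

The sum of $\Inf_i(g_0)\Inf_{i'}(g_0)$ over ordered pairs $i\ne i'$ in a common bucket has mean at most $1/(\eta^2L)$. It is at least $\sum_Kw_K(w_K-m_K)$. So, except with further probability $0.01$,
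\[
\sum_{K\text{ heavy}}(w_K-m_K)\le\frac8\tau\cdot\frac{100}{\eta^2L}\le\frac\tau{400}.
\]
Let $D$ consist of all variables in heavy buckets, except for one most influential variable in each. Put $g_1=\E_Dg_0$. By~\eqref{eq:inf}, $\|g_0-g_1\|_2^2\le\tau/400$.

Let $g_2$ be the result of applying the substitution of Step~3 to $g_1$. For random signs $\xi$, this substitution maps a uniform point to a uniform point. So $\E_\xi\|g-g_2\|_2^2\le\tau/400$, and $\|g-g_2\|_2\le\sqrt\tau/2$ except with probability $0.01$. The function $g_2$ is obtained from $g_1$ by renaming and negating variables and deleting irrelevant ones. Hence $\opt(g_2)=\opt(g_1)$, and the free variables of $g_2$ have influence at most $\tau/4$. The triangle inequality gives $\Inf_i(g)\le\tau$ for all free $i$, and $|\opt(g)-\opt(g_0)|\le\sqrt\tau\le\epsilon$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{eval}]
The empty word is trivial. Let $\alpha=((j_1,m_1),\ldots,(j_t,m_t))$ have weight $\ell\ge1$, and write $\phi_i=\phi_{y_{m_i}}$. By~\eqref{eq:phi},
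\[
\chi_\alpha=\eta^{-\ell}\,\Pi_\ell\Bigl(\prod_{i=1}^t\Pi_{j_i}\phi_i\Bigr).
\]
For $1\le j\le d$ and $0<\mu\le1/(4d^2)$, consider the finite difference
\[
\Delta_j=\frac1{j!\,\mu^j}\sum_{l=0}^j(-1)^{j-l}\binom jlT_{l\mu}.
\]
On monomials of degree $m$ it acts as multiplication by $\mu^{m-j}$ times a Stirling number of the second kind. This number is $0$ for $m<j$, is $1$ for $m=j$, and is always at most $j^m$. By Lemma~\ref{hyper}, every $\phi$ satisfies
\[
\|(\Delta_j-\Pi_j)\phi\|_{2d}\le\sum_{m>j}\mu^{m-j}d^m(2d)^{m/2}\|\phi\|_2\le C\mu\|\phi\|_2,\qquad\|\Pi_j\phi\|_{2d}\le C\|\phi\|_2.
\]
Put $\chi'=\eta^{-\ell}\Delta_\ell(\prod_i\Delta_{j_i}\phi_i)$. Changing one operator at a time and using H\"older's inequality, we get $\|\chi'-\chi_\alpha\|_2\le C\eta^{-d}\mu$.

Each noise operator is an expectation over a noisy copy of its argument. Each value of $\phi_i$ is the mean of a sign obtained with one query. We use independent randomness for the different factors of the product. This gives an unbiased estimator of $\chi'(x)$ that makes at most $C$ queries and is bounded by $C\eta^{-d}\mu^{-2d}$. Let $\hat\chi$ be the average of $\lceil\mu^{-4d-2}\rceil$ independent copies. Then $\E(\hat\chi-\chi_\alpha(x))^2\le C\eta^{-2d}\mu^2$, and it suffices to take $\mu=\eta^d\sqrt\zeta/C$ for a large enough $C$.
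\end{proof}

\end{document}
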